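\documentclass[11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\aug}{aug}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}
\title{Flats in the Torelli Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Vautaw proved that an Abelian subgroup of the Torelli group $\T$ of a closed surface of genus $g\geq 2$ has rank at most $2g-3$. We show that this bound holds for maps that need not be homomorphisms. First, we prove that for $d>2g-3$, a Lipschitz map from the grid $\{1,\dots,R\}^d$ to $\T$ has a fiber with at least $R^{\,d-(2g-3)-o(1)}$ points. The exponent is optimal. Second, we prove that if $\Z^d$, or any finitely generated nilpotent group of Hirsch length $d$, embeds coarsely in $\T$, then $d\leq 2g-3$. In particular, for $g\geq3$ the largest dimension of a quasi-flat in $\T$ is exactly $2g-3$. We also obtain the sharp bounds for surfaces with punctures and boundary.
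\end{abstract}

\section{Introduction}

This section fixes our language and recalls the earlier work. The main results are Theorems 4.1 and 4.2.

\subsection{Surfaces}

A \emph{surface} $\bR$ is a closed, connected, oriented surface $\overline{\bR}$ with finitely many points, the punctures, removed. We write $\M(\bR)$ for the group of mapping classes that fix each puncture. The \emph{Torelli group} $\T(\bR)$ is the kernel of the action of $\M(\bR)$ on $H_1(\overline{\bR})=H_1(\overline{\bR};\Z)$. We fix a surface $\bS$ of genus $g\geq2$ with $p\geq0$ punctures, and put
\[ \T=\T(\bS),\qquad n=2g-3+p,\qquad \xi=3g-3+p. \]

A \emph{curve} is an isotopy class of homotopically nontrivial, nonperipheral simple closed curves. It is nonseparating exactly when its class in $H_1(\overline{\bR})$ is nonzero. The Dehn twist about $\fr a$ is $D_{\fr a}$. A \emph{reduction system} $\fr E$ is a set of pairwise disjoint curves, and $\nu(\fr E)$ is the number of components of its complement. A reduction system on $\bS$ has at most $\xi$ curves. A \emph{multitwist} on $\fr E$ is a product of powers of twists about curves of $\fr E$. The \emph{curves of} a multitwist are those with nonzero exponent. Standard facts about mapping class groups can be found in \cite{FM}.

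\subsection{Maps between groups}

Let $\Sigma$ be a finite subset of $\T$. A map $f$ from the vertices of a graph to $\T$ is \emph{$\Sigma$--Lipschitz} if $f(v)^{-1}f(v')\in\Sigma$ whenever $v$ and $v'$ are adjacent. A map from a finitely generated group to $\T$ is \emph{regular} if it is $\Sigma$--Lipschitz on a Cayley graph, for some $\Sigma$, and its fibers have bounded cardinality. Injective homomorphisms and coarse embeddings are regular. For $g\geq3$ the group $\T$ is finitely generated \cite{J}. A \emph{quasi-flat} is then a quasi-isometric embedding of $\Z^d$ in $\T$ with its word metric, and this too is regular.

Suppose for the moment that $\bS$ is closed. Vautaw \cite{V} showed that $\Z^d$ is a subgroup of $\T$ if and only if $d\leq 2g-3$. Ivanov \cite{I2} gave another proof, with refinements for special subgroups. For the whole mapping class group, Behrstock and Minsky \cite{BM}, and independently Hamenst\"adt, showed that the largest dimension of a quasi-flat equals the largest rank of an Abelian subgroup. That theorem does not apply to quasi-flats of $\T$, which is exponentially distorted or worse \cite{BFP}. To our knowledge, the best bound so far for quasi-flats or coarsely embedded copies of $\Z^d$ in $\T$ is $d\leq 3g-5$. It follows from the cohomological dimension of $\T$, computed by Bestvina, Bux and Margalit \cite{BBM}, and the monotonicity theorems of Shalom \cite{Sh} and Sauer \cite{Sa}.

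Hagen and Sisto \cite{HS} recently showed that, for $g\geq3$, a product of $k$ nonabelian free groups embeds coarsely in $\T$ only if $k\leq g-1$. They remark that coarsely embedded flats are harder to control, since horospheres give examples of arbitrarily large dimension in hyperbolic groups. We will see that in $\T$ they nevertheless obey Vautaw's bound. The proof does not use his theorem.

\subsection{Complexes}

A \emph{complex} over a group $H$ is a chain complex of free left $\Z H$--modules, in nonnegative degrees, with a chosen basis in each degree. A \emph{cell} is an element $\gamma e$, where $\gamma\in H$ and $e$ is in the basis, and $\gamma$ is its \emph{position}. A \emph{subcomplex} is always spanned by part of the basis, and a complex is \emph{finite} if its basis is finite. A \emph{resolution} is a complex that resolves the trivial module $\Z$. Its augmentation is written $\aug$.

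Let $A\cong\Z^k$ be a subgroup of $H$, possibly trivial, acting by translations on the standard cubical structure of $\mathbb R^k$. The \emph{block} $B(A,s)$ is the complex $\Z H\otimes_{\Z A}C_*(\mathbb R^k)$ with all degrees raised by $s\geq0$. We disregard the overall sign of its differential. The cells with position in any one coset $\gamma A$ form a copy of $\mathbb R^k$.

A \emph{block complex} is a complex whose basis is partitioned into a well-ordered family of finite sets, such that each set together with the earlier ones spans a subcomplex, and spans a block modulo the earlier ones. By induction along the ordering, any finitely many cells lie in a subcomplex made of finitely many of these blocks.

\section{Reduction Systems and Resolutions}

Throughout this section, $x\in H_1(\overline{\bS})$ is a fixed primitive class. A reduction system on $\bS$ is \emph{$x$--adapted} if each of its curves is nonseparating and has algebraic intersection number zero with $x$. An \emph{$x$--group} is a subgroup of $\T$, possibly trivial, consisting of multitwists on one $x$--adapted system. It is free Abelian of rank at most $\xi$.

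We say that a subgroup $H\leq\T$ has \emph{height} $\leq k$ if it has a resolution which is a block complex, all of whose blocks $B(A,s)$ have $A$ an $x$--group and $s\leq k$. An $x$--group has height $\leq0$. Our aim is Theorem 2.1, which bounds the height of every subgroup by $n$.

\begin{lemma}
Let $H\leq\T$ act cellularly on a contractible CW complex. Suppose that the stabilizer $H_c$ of each cell $c$ fixes $c$ pointwise and has height $\leq k-\dim c$. Then $H$ has height $\leq k$.
\end{lemma}

\begin{proof}
Choose a cell $c$ in each orbit, and a resolution $P_c$ over $H_c$ as in the definition. By Wall's construction \cite{W}, the sum of the complexes $\Z H\otimes_{\Z H_c}P_c$, with degrees raised by $\dim c$, has a differential making it a resolution over $H$. On the summand of $c$, this is $\pm$ the differential of $P_c$, plus terms in the summands of cells of smaller dimension. Order the blocks first by $\dim c$, then by a well-ordering of the orbits, and then as in $P_c$. A block $B(A,s)$ of $P_c$ has become a block $B(A,s+\dim c)$ over $H$.
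\end{proof}

Let $\bR$ be any surface and $y\in H_1(\overline{\bR})$ a primitive class. A reduction system on $\bR$ \emph{carries} $y$ if its curves are nonseparating and $y$ lies in the rational span of their classes. We will use two known contractible complexes.
\begin{itemize}
\item[(i)] Let $\bR$ be closed of genus at least $2$. The \emph{complex of cycles} for $y$, due to Bestvina, Bux and Margalit \cite{BBM}, is a contractible cell complex on which $\T(\bR)$ acts. Its cells correspond to certain oriented reduction systems $\fr E$ carrying $y$. The cell of $\fr E$ is a polytope of weightings of $\fr E$, of dimension $\nu(\fr E)-1$ (\cite{BBM}, Lemma 2.1). An element of $\T(\bR)$ that preserves $\fr E$ fixes each of its oriented curves (\cite{I1}, Theorem 1.2), and so fixes the cell pointwise.
\item[(ii)] Let $\fr E$ be a nonempty reduction system on a surface $\bR$ with $\chi(\bR)<0$, and let $\bR'$ be $\bR$ with one more puncture. Consider the reduction systems on $\bR'$ that map onto $\fr E$ when this puncture is filled. Kent, Leininger and Schleimer (\cite{KLS}, Theorem 7.1) showed that they form a tree. Its vertices are the systems that map bijectively to $\fr E$. Its edges are the systems with one extra curve, in which two curves bound an annulus containing the new puncture.
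\end{itemize}

\begin{lemma}
Let $\bR$ have positive genus and negative Euler characteristic, and let $y\in H_1(\overline{\bR})$ be primitive. Let $H\leq\T$ have a homomorphism to $\T(\bR)$. Suppose that for every $\fr E$ on $\bR$ carrying $y$, the subgroup $H_{\fr E}$ fixing each curve of $\fr E$ has height $\leq k+1-\nu(\fr E)$. Then $H$ has height $\leq k$.
\end{lemma}

\begin{proof}
We first show that the hypothesis survives the filling of a puncture, provided that the Euler characteristic stays negative. Let $\fr E$ carry $y$ on the filled surface, and let $H_{\fr E}$ act on the tree in (ii). All vertices and edges of this tree carry $y$. A vertex $\fr E'$ has $\nu(\fr E')=\nu(\fr E)$ and stabilizer $H_{\fr E'}$. An edge $\fr E''$ has $\nu(\fr E'')=\nu(\fr E)+1$. Its stabilizer is $H_{\fr E''}$, because a mapping class exchanging the two boundary curves of the punctured annulus would reverse a nonzero homology class. By Lemma 2.1, $H_{\fr E}$ has height $\leq k+1-\nu(\fr E)$.

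So we may assume that $\bR$ is either closed of genus at least $2$ or a once-punctured torus. In the first case, apply Lemma 2.1 to the complex of cycles. In the second case $\T(\bR)$ is trivial. Then $H=H_{\fr E}$, where $\fr E$ is the single curve representing $y$, and $\nu(\fr E)=1$.
\end{proof}

\begin{theorem}
Every subgroup of $\T$ has height $\leq n$.
\end{theorem}

\begin{proof}
By Lemma 2.2 with $\bR=\bS$ and $y=x$, it suffices to prove the following: if $\fr E$ carries $x$ and $H\leq\T$ fixes each curve of $\fr E$, then $H$ has height $\leq n+1-\nu(\fr E)$. We use downward induction on the number of curves of $\fr E$. These curves are nonzero in homology, so $H$ preserves their orientations, and hence their sides. Thus $H$ maps to $\M(\bR)$ for each component $\bR$ of $\bS-\fr E$, regarded as a punctured surface.

\smallskip\noindent\textbf{Case 1}\quad Some component $\bR$ has positive genus.

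If $\fr a$ and $\fr b$ are oriented curves in $\bR$ and $\gamma\in H$, then $\langle\gamma\fr a,\fr b\rangle=\langle\fr a,\fr b\rangle$, as one computes in $\overline{\bS}$. The intersection form of $\overline{\bR}$ is nondegenerate, so $H$ maps into $\T(\bR)$. Choose any primitive $y\in H_1(\overline{\bR})$. If $\fr E'$ carries $y$ on $\bR$, then $\fr E\cup\fr E'$ is a larger system carrying $x$ on $\bS$, and
\[ \nu(\fr E\cup\fr E')=\nu(\fr E)+\nu(\fr E')-1. \]
By induction, Lemma 2.2 applies with $k=n+1-\nu(\fr E)$.

\smallskip\noindent\textbf{Case 2}\quad Every component $\bR_i$ is a sphere, with $b_i\geq3$ punctures.

By the Birman exact sequence, $\M(\bR_i)$ is an iterated extension of $b_i-3$ free groups. Also
\[ \sum_i(b_i-3)=-\chi(\bS)-\nu(\fr E)=n+1-\nu(\fr E). \]
So $H$ has a subnormal series of this length, with free (possibly trivial) quotients, ending at the kernel $A$ of $H\to\prod\M(\bR_i)$. The group $A$ consists of multitwists on $\fr E$. Since the curves of $\fr E$ are disjoint and $x$ is in their span, $\fr E$ is $x$--adapted, and $A$ has height $\leq0$. A free group acts freely on a tree, so by Lemma 2.1 each step of the series adds at most $1$ to the height.
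\end{proof}

\section{Multitwists and Small Cochains}

In the resolution given by Theorem 2.1, every cell of degree greater than $n$ lies in a block with a nontrivial group of multitwists. We will use these multitwists to push a cocycle of such a degree away from any prescribed finite set, at a cost smaller than any power of the cardinality of the set. This requires several classes $x$ at once.

By Bestvina, Bromberg and Fujiwara (\cite{BBF}, Proposition 5.8), there is a subgroup $G\leq\T$ of finite index such that, for every $\gamma\in G$ and every curve $\fr a$, either $\gamma\fr a=\fr a$ or $\gamma\fr a$ intersects $\fr a$. We fix $G$. From now on all complexes are over $G$.

Let $|\gamma|$ denote word length in $\M(\bS)$ for a fixed finite generating set. Fix a complete marking $\mu$ of $\bS$. For a curve $\fr a$, let $d_{\fr a}(\cdot,\cdot)$ be the diameter of the union of the projections of its two arguments to the annular complex of $\fr a$. An argument is either a curve intersecting $\fr a$ or an element $\gamma\in G$, standing for $\gamma\mu$. The function $d_{\fr a}$ satisfies the triangle inequality, and there is a constant $K\geq1$ with the following properties, for all $\gamma\in G$.
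\begin{itemize}
\item[(P1)] We have $d_{\fr a}(1,\gamma)\leq K(1+|\gamma|)$ for all $\fr a$, and $d_{\fr a}(1,\gamma)>K$ for at most $K(1+|\gamma|)$ curves $\fr a$.
\item[(P2)] If $D_{\fr a}$ has exponent $k$ in the multitwist $\tau$, then $d_{\fr a}(\gamma,\tau\gamma)\geq|k|-K$.
\item[(P3)] If $\fr a$ intersects $\fr b$, then $d_{\fr a}(\gamma,\fr b)\leq K$ or $d_{\fr b}(\gamma,\fr a)\leq K$.
\end{itemize}
The first two come from Masur and Minsky (\cite{MM}, Theorem 6.12 and Section 2.4), and the third is Behrstock's inequality (\cite{B}, Theorem 4.3).

Put $m=(2g-1)\xi+1$. In some basis of $H_1(\overline{\bS})$, let $x_i=(1,i,\dots,i^{2g-1})$ for $1\leq i\leq m$. These classes are primitive, and any $2g$ of them are linearly independent. An \emph{$i$--twist} is a nontrivial multitwist in $G$ on an $x_i$--adapted system, whose nonzero exponents all have absolute value at least $4K$. A $G$--conjugate of an $i$--twist is an $i$--twist. Two multitwists \emph{cross} if a curve of one intersects a curve of the other. Multitwists that do not cross commute.

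\begin{lemma}\leavevmode
\begin{itemize}
\item[\rm(i)] Distinct $G$--conjugates of a multitwist cross.
\item[\rm(ii)] If $\tau_i$ is an $i$--twist for each $1\leq i\leq m$, then two of the $\tau_i$ cross.
\item[\rm(iii)] Let each of $\tau_1,\dots,\tau_k$ be an $i$--twist for some $i$. Suppose that this sequence has $r$ disjoint intervals, each containing two terms that cross. Let $e_1,\dots,e_k$ be independent, each uniformly distributed on a finite set of at least $T$ integers. Then $\tau_1^{e_1}\cdots\tau_k^{e_k}$ takes any given value with probability at most $(2T^{-1/2})^r$.
\end{itemize}
\end{lemma}

\begin{proof}
(i)\quad If $\tau$ and $\gamma\tau\gamma^{-1}$ do not cross, then $\gamma$ fixes each curve of $\tau$, by the choice of $G$. So $\gamma\tau\gamma^{-1}=\tau$.

(ii)\quad Choose a curve of each $\tau_i$. If no two of the $\tau_i$ cross, then at most $\xi$ different curves are chosen, so one is chosen at least $2g$ times. Its homology class is nonzero and orthogonal to $2g$ independent classes, which is impossible.

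(iii)\quad This is a ping-pong estimate. Let $\Pi_j$ be the average of left translation by $\tau_j^{e_j}$ on $\ell^2(G)$. Each $\Pi_j$ has norm at most $1$. The probability in question is a matrix entry of $\Pi_1\cdots\Pi_k$, so it is at most the norm of this product. In each of the $r$ intervals, choose a crossing pair at minimal distance. The terms between them commute with both, so we may rearrange the product to make the pair adjacent. It remains to show that $\|\Pi_j\Pi_l\|\leq2T^{-1/2}$ when a curve $\fr a$ of $\tau_j$ intersects a curve $\fr b$ of $\tau_l$.

Let $\Omega=\{\gamma: d_{\fr a}(\gamma,\fr b)\leq K\}$. Two points of $\Omega$ have $d_{\fr a}$--distance at most $2K$, so by (P2) the sets $\tau_j^e\Omega$, $e\in\Z$, are disjoint. Hence $\|\Pi_j1_\Omega\|\leq T^{-1/2}$. By (P3) and (P2), the sets $\tau_l^e(G-\Omega)$ are also disjoint, so $\|1_{G-\Omega}\Pi_l\|=\|\Pi_l^*1_{G-\Omega}\|\leq T^{-1/2}$. Finally, $\Pi_j\Pi_l=\Pi_j1_\Omega\Pi_l+\Pi_j1_{G-\Omega}\Pi_l$.
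\end{proof}

Define the \emph{size} of $\sum n_\gamma\gamma\in\Z G$ to be $\sum|n_\gamma|(1+|\gamma|)$. Size is subadditive and submultiplicative. The size of a finite subset of $G$ is that of the sum of its elements. The next lemma is an approximate partition of unity in $\Z G$.

\begin{lemma}
Fix an $i$--twist $t_i$ for each $i$, and let $0<\epsilon\leq1$. There are $0<\eta<\epsilon$ and $L\geq1$ such that, for all large $N$ and every $X\subset G$ with at most $N$ elements, there is $X^+\subset G$ with at most $N^L$ elements and with the following property.

Let $Z\subset G$ have size at most $N^\eta$, and put $\Theta_i=\{zt_iz^{-1}:z\in Z\}$. Then there are elements $Q_i$, $V_0$, $W_{i\tau}$, $V_{i\tau}$ of $\Z G$, for $1\leq i\leq m$ and $\tau\in\Theta_i$, such that
\begin{itemize}
\item[\rm(a)] $1=Q_1+\dots+Q_m+V_0$ and $Q_i=W_{i\tau}(1-\tau)+V_{i\tau}$;
\item[\rm(b)] $Q_i$ and $W_{i\tau}$ have size at most $N^\epsilon$;
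\item[\rm(c)] if $z\in Z$, then the supports of $V_0z$ and $V_{i\tau}z$ miss $X$;
\item[\rm(d)] if $z\in Z-X^+$ and $\tau=zt_iz^{-1}$, then the supports of $Q_iz$ and $W_{i\tau}z$ miss $X$.
\end{itemize}
\end{lemma}

\begin{proof}
Implied constants may depend on $\epsilon$ and the $t_i$. Let $J=\max|t_i|$, choose an integer $\lambda\geq4KJ+1$, and put
\[ r=\lceil32/\epsilon\rceil,\quad \ell=2r^2m,\quad \eta=\frac{\epsilon}{8\ell},\quad T=\lceil N^{\epsilon/4}\rceil,\quad T_s=\lambda^{\ell-s}T\quad(1\leq s\leq\ell). \]
We will choose integers $e_s\in(T_s,2T_s]$. A \emph{word} is a formal product
\[ \tau_1^{e_{s_1}}\cdots\tau_k^{e_{s_k}},\qquad s_1<\dots<s_k, \]
possibly empty, whose \emph{letters} $\tau_j$ lie in $\bigcup\Theta_i$. There are at most $(1+mN^\eta)^\ell=O(N^{\epsilon/8})$ words. Each letter satisfies $|\tau^e|\leq J|e|+2N^\eta$, so every word represents an element of length $O(T)$.

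\smallskip
(a), (b)\quad For $1\leq k\leq rm$, let $i\in\{1,\dots,m\}$ be congruent to $k$ modulo $m$, let $s=2r(k-1)$, and put
\[ U_k=\sum_{j=0}^{2r}(-1)^j\sum\tau_1^{e_{s+1}}\cdots\tau_j^{e_{s+j}},\qquad E_k=1-U_k. \]
The inner sum is over all sequences $\tau_1,\dots,\tau_j$ in $\Theta_i$ with consecutive terms distinct. Define
\[ Q_i=\sum_{k\equiv i}E_1\cdots E_{k-1}U_k,\qquad V_0=E_1\cdots E_{rm}. \]
The first identity in (a) is a telescoping sum.

Now fix $\tau\in\Theta_i$ and $k\equiv i$. Pair each word $w$ of $U_k$ that has $j<2r$ letters, and does not end in $\tau$, with the word $w\tau^{e}$, where $e=e_{s+j+1}$. This pair contributes
\[ \pm w(1-\tau^e)=\pm w(1+\tau+\dots+\tau^{e-1})(1-\tau). \]
Every unpaired word has $2r$ letters. Multiplying on the left by $E_1\cdots E_{k-1}$ and summing over $k\equiv i$ gives the second identity, with $V_{i\tau}$ collecting the unpaired terms. The element $Q_i$ is a signed sum of $O(N^{\epsilon/8})$ words. The element $W_{i\tau}$ is a signed sum of $O(N^{\epsilon/8}T)$ terms $w\tau^j$, where $w$ is a word and $0\leq j\leq2T_1$. So both have size $O(N^{\epsilon/8}T^2)$, which gives (b).

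\smallskip
(c)\quad Choose the $e_s$ independently and uniformly. A word of $V_{i\tau}$ contains $r$ disjoint pairs of adjacent crossing letters, by Lemma 3.1(i). No $E_k$ contains the empty word, so a word of $V_0$ splits into $r$ intervals, each containing an $i$--twist for every $i$. By Lemma 3.1(ii) and (iii), a word of either kind lies in $XZ^{-1}$ with probability at most
\[ N^{2}\,(2T^{-1/2})^r\leq2^rN^{-2}. \]
There are $O(N)$ words, so for large $N$ some choice of the $e_s$ satisfies (c).

\smallskip
(d)\quad Call $y'$ a \emph{predecessor} of $y\in G$ if $y=\tau^ey'$, where $1\leq e\leq2T_1$, the multitwist $\tau$ is a $G$--conjugate of some $t_i$, and $d_{\fr a}(1,y)>K$ for every curve $\fr a$ of $\tau$. Such a $\tau$ has at most $\xi$ curves, and its exponents lie in a fixed finite set. So by (P1), an element of length at most $N$ has $O(TN^\xi)$ predecessors. Put
\[ X'=\bigcup_{i}\ \bigcup_{0\leq j\leq2T_1}Xt_i^{-j}. \]
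Let $X^+$ consist of all $y_k$ for which there is a sequence $y_0,\dots,y_k$ of elements of length at most $N$, with $0\leq k\leq\ell$, with $y_0\in X'$, and with each $y_j$ a predecessor of $y_{j-1}$. This set does not depend on $Z$ or on the $e_s$. It has at most $N^L$ elements, for some $L$ depending only on $\ell$ and $\xi$.

If $\tau=zt_iz^{-1}$, then $w\tau^jz=wzt_i^j$. So it suffices to show that if $z\in Z$ and $wz\in X'$ for a word $w=\tau_1^{e_{s_1}}\cdots\tau_k^{e_{s_k}}$, then $z\in X^+$. Let $y_j$ be obtained from $wz$ by deleting the first $j$ factors. Then $y_0=wz$, $y_k=z$, and $|y_j|=O(T)\leq N$. For $j\geq1$ and $s=s_j$, we have
\[ |y_j|\leq 2J\sum_{s'>s}T_{s'}+O(N^\eta)\leq\frac{T_s}{2K}+O(N^\eta). \]
Hence, for each curve $\fr a$ of $\tau_j$, (P1) and (P2) give
\[ d_{\fr a}(1,y_{j-1})\geq d_{\fr a}(y_j,\tau_j^{e_s}y_j)-d_{\fr a}(1,y_j)\geq T_s-\tfrac12T_s-O(N^\eta)>K. \]
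Thus $y_j$ is a predecessor of $y_{j-1}$, and $z\in X^+$.
\end{proof}

A \emph{$d$--cochain} on a finite complex is a \emph{finitely supported} integer function $a$ on its $d$--cells. We identify a cell with its indicator function. The coboundary $\delta a=a\circ\partial$ is again finitely supported, and it commutes with the left action of $G$ by translation. Put
\[ \size(a)=\sum|a(\gamma e)|\,(1+|\gamma|), \]
so that $\size(Qa)\leq\size(Q)\size(a)$ for $Q\in\Z G$. We say that $a$ \emph{vanishes on} $X\subset G$ if it is zero on all cells with position in $X$. The cochains form a finitely generated free $\Z G$--module. So a $G$--equivariant homomorphism $\theta$ between groups of cochains multiplies size by at most a constant, and there is a finite set $\Sigma$ such that $\theta a$ vanishes on $X$ whenever $a$ vanishes on $X\Sigma$.

The next two lemmas have the form: \emph{for every small $a$ with $\delta a\approx0$, there are small cochains satisfying certain relations $\approx$.} This is an abbreviation for the following.
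\begin{quote}
For every $\epsilon>0$ there are $\eta>0$ and $L\geq1$ such that, for all large $N$ and every $X\subset G$ with at most $N$ elements, there is $X^+\subset G$ with at most $N^L$ elements and with this property. If $\size(a)\leq N^\eta$ and $\delta a$ vanishes on $X^+$, then the required cochains exist with size at most $N^\epsilon$, and the two sides of each relation agree on $X$.
\end{quote}
Note that $X^+$ does not depend on $a$. A fixed finite number of such statements may be applied in succession. Indeed, suppose that the later ones, together with the final conclusion, require sizes at most $N^{\eta'}$ and agreement on a set $X'$ with at most $N^{L'}$ elements. Then we apply the earlier one with $X'$, $N^{L'}$ and $\eta'/2L'$ in place of $X$, $N$ and $\epsilon$. For the same reason, we may apply fixed equivariant homomorphisms, and form sums with a bounded number of terms.

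\begin{lemma}
Let $d>n$, and let $C$ be a finite complex. For $1\leq i\leq m$, let $C_i$ be a complex containing $C$ such that $C_i/C$ is a block $B(A_i,s_i)$, where $A_i\leq G$ is an $x_i$--group and $s_i\leq n+1$. For every small $d$--cochain $a$ on $C$ with $\delta a\approx0$, there are small $d$--cochains $a_i$ on $C_i$ with
\[ \delta a_i\approx0\qquad\text{and}\qquad a\approx a_1|_C+\dots+a_m|_C. \]
\end{lemma}

\begin{proof}
Extend cochains on $C$ by zero, and write $\delta_i$ for the coboundary of $C_i$. Then $\delta_ia=\delta a+\theta_ia$, where $\theta_i$ is equivariant and takes values in the cochains supported on the block. On these cochains, $\delta_i$ is the coboundary of the block. Put $b_i=\theta_ia$. Since $\delta_i^2=0$, we have $\delta_ib_i=-\theta_i\delta a$.

If some $A_i$ is trivial, then its block has no cells of degree $d+1$, so $b_i=0$. We take $a_i=a$ for this $i$, and take the other cochains to be zero.

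Otherwise, each $A_i$ contains an $i$--twist $t_i$. Since $A_i$ is Abelian, $t_i$ acts on the free resolution $C_*(\mathbb R^k)$ by a $\Z A_i$--linear map homotopic to the identity. The same is therefore true on the finitely supported cochains of $\mathbb R^k$. Translating the homotopy by $G$, we obtain an equivariant operator $\sigma_i$ on the cochains of the block, which preserves each coset $\gamma A_i$. On the cochains supported over this coset,
\[ \delta_i\sigma_i+\sigma_i\delta_i=1-\gamma t_i\gamma^{-1}. \]

Given $X$ and $\epsilon\leq1$, take $\eta$ and $X^+$ from Lemma 3.2. We may assume that $\size(a)\leq N^{\eta/2}$, and that both $\delta a$ and $\sigma_i\delta_ib_i=-\sigma_i\theta_i\delta a$ vanish on $X^+$. Let $Z$ be the set of positions in the supports of $a$, $\delta a$, all $b_i$, and all $\sigma_i\delta_ib_i$. It has size at most $N^\eta$, so Lemma 3.2 applies. For $\tau\in\Theta_i$, let $b_{i\tau}$ be the part of $b_i$ at the positions $z$ with $zt_iz^{-1}=\tau$. These positions form a union of cosets of $A_i$, so $\sigma_i$ and $\delta_i$ respect this decomposition. Define
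\[ a_i=Q_ia-\sum_{\tau\in\Theta_i}W_{i\tau}\,\sigma_ib_{i\tau}. \]
By (b), this has size $O(N^{2\epsilon})$, which suffices as $\epsilon$ is arbitrary. By (a),
\[ a-\sum_ia_i|_C=V_0a,\qquad
\delta_ia_i=Q_i\,\delta a+\sum_\tau W_{i\tau}\,\sigma_i\delta_ib_{i\tau}+\sum_\tau V_{i\tau}b_{i\tau}. \]
The terms containing $V_0$ or $V_{i\tau}$ vanish on $X$ by (c). The others vanish on $X$ by (d).
\end{proof}

For each $i$, let $P_i$ be a resolution over $G$ given by Theorem 2.1 for the class $x_i$. Put $P=P_1$. It has no cells of degree greater than $n+\xi$, but it is not finite, so we work with its finite subcomplexes.

\begin{lemma}
Every finite subcomplex $F\subset P$ lies in a finite subcomplex $F'\subset P$ with the following property. If $d>n$, then for every small $d$--cochain $a$ on $F'$ with $\delta a\approx0$, there is a small $(d-1)$--cochain $b$ on $F$ with $a|_F\approx\delta b$.
\end{lemma}

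\begin{proof}
There are equivariant chain maps $\phi_i\colon P\to P_i$ and $\psi_i\colon P_i\to P$, and equivariant homotopies $\omega_i$, with $1-\psi_i\phi_i=\partial\omega_i+\omega_i\partial$. Choose a subcomplex $C_i\subset P_i$ that contains $\phi_i(F)$ and consists of finitely many blocks, say $l_i$. Choose $F'$ to contain $F$, all $\psi_i(C_i)$, and all $\omega_i(F)$.

Let $C_i(k)$ be the subcomplex formed by the first $k$ blocks of $C_i$, and let $M(k_1,\dots,k_m)$ be the mapping cone of
\[ \textstyle\sum\psi_i\colon\ C_1(k_1)\oplus\dots\oplus C_m(k_m)\longrightarrow F'. \]
Thus $M(0,\dots,0)=F'$. Increasing $k_i$ by one adds a block $B(A,s)$, with $A$ an $x_i$--group and $s\leq n+1$. So Lemma 3.3 applies to $M(k_1,\dots,k_m)$ whenever $k_i<l_i$ for all $i$. Apply it to $a$, then to each of the resulting cochains, and so on, stopping in each branch as soon as some $k_i$ equals $l_i$. The number of applications depends only on the $l_i$.

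A cochain on the cone of $\psi_i\colon C_i\to F'$ is a pair $(a',b')$, and its coboundary is $(\delta a',\psi_i^*a'-\delta b')$. We have therefore written $a\approx\sum a'$ with a bounded number of terms. Each term $a'$ is a small cochain on $F'$ such that $\delta a'\approx0$ and $\psi_i^*a'\approx\delta b'$, for some $i$ and some small cochain $b'$ on $C_i$. For such a term,
\[ a'|_F=\phi_i^*\psi_i^*a'+\omega_i^*\delta a'+\delta\omega_i^*a'\approx\delta(\phi_i^*b'+\omega_i^*a'). \]
Summing over the terms gives $b$.
\end{proof}

We now assemble these primitives into a homotopy, which will not be equivariant.

\begin{theorem}
Every finite subcomplex $F\subset P$ lies in a finite subcomplex $F'\subset P$ with the following property. Let $\epsilon>0$, let $N$ be large, and let $X\subset G$ have at most $N$ elements. Then there is an additive map $h$ of degree $-1$, from the cochains of degree $>n$ on $F'$ to the cochains on $F$, such that for each cell $c$ of $F'$ of degree $>n$, with position $\gamma$,
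\begin{itemize}
\item[\rm(i)] $\size(\gamma^{-1}hc)\leq N^\epsilon$, and
\item[\rm(ii)] $c|_F-\delta hc-h\delta c$ vanishes on $X$.
\end{itemize}
\end{theorem}

\begin{proof}
We prove more. We allow a family of sets $X_\gamma$, $\gamma\in G$, each with at most $N$ elements, and require vanishing on $X_\gamma$ in (ii). We show by downward induction on $d>n$ that this statement holds, for all $F$, with $h$ defined in degrees $\geq d$. For $d>n+\xi$ there is nothing to prove.

Suppose that it holds for $d+1$. Given $F$, take $F_1\supset F$ from Lemma 3.4, and then take $F'\supset F_1$ from the induction hypothesis. Given $\epsilon$, take $\eta\leq\epsilon$ and $L$ from Lemma 3.4 in degree $d$, and put $X_\gamma^*=\gamma(\gamma^{-1}X_\gamma)^+$. Choose a finite set $\Sigma$ such that, if a cell $c$ of $F'$ has position $\gamma$, then the cells in $\delta c$ have positions in $\gamma\Sigma$. The sets
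\[ X'_z=X_z\cup\bigcup_{\gamma\in z\Sigma^{-1}}X_\gamma^* \]
have at most $N^{L+1}$ elements. Apply the induction hypothesis to this family, with $N^{L+1}$ in place of $N$. We obtain a map $h'$, defined in degrees $\geq d+1$ and with values on $F_1$, for which the bound in (i) is $N^{\eta/2}$. In these degrees let $h$ be $h'$ followed by restriction to $F$.

Now let $c$ be a $d$--cell of $F'$ with position $\gamma$, and put $a=c|_{F_1}-h'\delta c$. Then $\size(\gamma^{-1}a)=O(N^{\eta/2})\leq N^\eta$. Moreover,
\[ \delta a=(\delta c)|_{F_1}-\delta h'(\delta c)-h'\delta(\delta c) \]
vanishes on $X_\gamma^*$, by (ii) for the cells in $\delta c$. Lemma 3.4, applied to $\gamma^{-1}a$, gives a cochain $b$ on $F$ such that $\size(\gamma^{-1}b)\leq N^\epsilon$ and $a|_F-\delta b$ vanishes on $X_\gamma$. We set $hc=b$.
\end{proof}

\section{Flats in the Torelli Group}

We now pull the homotopy of Theorem 3.1 back to the domain of a map, and extend it to the lower degrees there. The extension follows Gromov's filling proof of the waist inequality \cite{G}. Inequalities of waist type have also been used by Hume \cite{H} to obstruct regular maps between other spaces. Cochains on a CW complex have integer values, and $\|\cdot\|$ is their $\ell^1$ norm. Two lemmas are needed for the first theorem.

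\begin{lemma}
Fix a finite set $\Sigma\subset\T$, an integer $\beta$, and $\epsilon>0$. There is a finite subcomplex $F'\subset P$ with the following property. Let $Y$ be a regular CW complex with $N$ cells, in which each closed cell meets at most $\beta$ others. Let $f$ be a $\Sigma$--Lipschitz map from the vertices of $Y$ to $\T$, whose fibers have at most $\Delta$ points. Then there are a cochain map $u^*$ from the cochains on $F'$ to the cochains on $Y$, and an additive map $\kappa$ of degree $-1$ between the same groups, defined in degrees $>n$, such that
\begin{itemize}
\item[\rm(i)] $\|u^*c\|=O(\Delta)$ and $\|\kappa c\|=O(\Delta N^\epsilon)$ for cells $c$, and both are zero for all but finitely many $c$;
\item[\rm(ii)] $u^*c=\delta\kappa c+\kappa\delta c$ in degrees $>n$;
\item[\rm(iii)] $\sum\aug(c)\,u^*c=1$, where the sum is over the $0$--cells of $F'$.
\end{itemize}
The implied constants do not depend on $Y$ or $f$.
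\end{lemma}

\begin{proof}
Write $f(v)=f_0(v)\gamma_v$, where $f_0(v)\in G$ and $\gamma_v$ lies in a fixed finite set of coset representatives. Replacing $f$ by $f_0$ enlarges $\Sigma$ to a fixed finite set and multiplies $\Delta$ by at most $[\T:G]$. So we may assume that $f$ maps to $G$.

We construct a chain map $u\colon C_*(Y)\to P$ such that, for each cell $\alpha$ of $Y$ and each vertex $v$ of $\alpha$, the chain $f(v)^{-1}u(\alpha)$ lies in a finite set depending only on $\Sigma$ and $\beta$. Put $u(v)=f(v)e_0$, where $e_0$ is a fixed $0$--chain with $\aug(e_0)=1$. Once $u$ is defined in dimensions below that of $\alpha$, choose a vertex $v$ of $\alpha$. Then $f(v)^{-1}u(\partial\alpha)$ lies in a fixed finite set of reduced cycles. Choose a filling in $P$ of each of these, and translate the appropriate one by $f(v)$ to obtain $u(\alpha)$.

The image of $u$ lies in a finite subcomplex $F$ depending only on $\Sigma$ and $\beta$. Take $F'$ from Theorem 3.1, and let $u^*$ be the pullback by $u$. A cell $c$ with position $\gamma$ occurs in $u(\alpha)$ only if $f$ sends the vertices of $\alpha$ to within a bounded distance of $\gamma$, and then its coefficient is bounded. So $\|u^*c\|=O(\Delta)$. Since $u$ preserves the augmentation, (iii) holds.

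Let $X$ be the set of positions occurring in the chains $u(\alpha)$. It has $O(N)$ elements, and $u^*$ kills every cochain that vanishes on $X$. Take $h$ from Theorem 3.1, and put $\kappa=u^*h$. This gives (ii) and the bound on $\|\kappa c\|$. Finally, $\kappa c=0$ unless the position of $c$ is within distance $O(N^\epsilon)$ of $X$, and there are only finitely many such cells.
\end{proof}

\begin{lemma}
Let $Y$ be the cube $[1,R]^d$, divided into unit cubes. Every cocycle $z$ of positive degree on $Y$ is $\delta b$ for some $b$ with $\|b\|\leq dR\|z\|$.
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Among the $R$ slices on which the first coordinate is an integer, choose one where the restriction $z_0$ of $z$ has $\|z_0\|\leq\|z\|/R$. Let $\pi$ be the projection to this slice. The prisms joining cells to their projections give a chain homotopy from $\pi$ to the identity, and each cell lies in at most $R$ prisms. So $z-\pi^*z_0=\delta b_1$ with $\|b_1\|\leq R\|z\|$. By induction, $z_0=\delta b_0$ with $\|b_0\|\leq(d-1)\|z\|$. Since $\|\pi^*b_0\|=R\|b_0\|$, we may take $b=b_1+\pi^*b_0$.
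\end{proof}

\begin{theorem}
Let $\bS$ have genus $g\geq2$ and $p\geq0$ punctures, and let $d>2g-3+p$. Fix a finite set $\Sigma\subset\T$ and $\epsilon>0$. For all large $R$, every $\Sigma$--Lipschitz map from the grid $\{1,\dots,R\}^d$ to $\T$ has a fiber with at least
\[ R^{\,d-(2g-3+p)-\epsilon} \]
points.
\end{theorem}

\begin{proof}
Let $\Delta$ be the cardinality of the largest fiber. Apply Lemma 4.1 to $Y=[1,R]^d$, with $\epsilon/2d$ in place of $\epsilon$. Thus $\|\kappa c\|=O(\Delta R^{\epsilon/2})$ in degrees $>n$.

We extend $\kappa$ to the degrees $j=n,n-1,\dots,1$, keeping the identity (ii). Suppose that this has been done above degree $j$. For a $j$--cell $c$ of $F'$, put
\[ z_c=u^*c-\kappa\delta c. \]
Then $\delta z_c=u^*\delta c-\delta\kappa\delta c=\kappa\delta\delta c=0$. Let $\kappa c$ be the primitive of $z_c$ given by Lemma 4.2. Since $F'$ is a fixed finite complex, each step multiplies the bound on $\|\kappa c\|$ by $O(R)$. Also, $\kappa$ remains zero on all but finitely many cells.

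For a $0$--cell $c$, the same formula defines a $0$--cocycle $z_c$, that is, a constant integer function on the $R^d$ vertices. It satisfies $\|z_c\|=O(\Delta R^{n+\epsilon/2})$. Summing over the $0$--cells $c$ and the $1$--cells $c'$ of $F'$, we find
\begin{equation}\label{sum}
\sum_c\aug(c)\,z_c=1-\sum_{c'}\aug(\partial c')\,\kappa c'=1.
\end{equation}
So some $z_c$ is nonzero, and then $R^d\leq\|z_c\|=O(\Delta R^{n+\epsilon/2})$.
\end{proof}

Take $g$ disjoint curves cutting off one-holed tori, and add a pants decomposition of the remaining planar surface. This gives $n$ distinct separating curves (if $g=2$ and $p=0$, the first two coincide). The twists about them generate a subgroup $\Z^n\leq\T$. Projecting the grid onto $n$ of its coordinates gives a Lipschitz map to this subgroup whose fibers have $R^{d-n}$ points. So the exponent $d-n$ in Theorem 4.1 cannot be increased. We do not know whether the factor $R^{-\epsilon}$ can be replaced by a constant.

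Theorem 4.1 already rules out regular maps $\Z^d\to\T$ for $d>n$. To treat nilpotent groups, we replace Lemma 4.2 by the familiar fact that their filling functions are polynomially bounded. A finitely generated torsion-free nilpotent group $\Lambda$ of Hirsch length $d$ is a cocompact lattice in a simply connected nilpotent Lie group $Y$ of dimension $d$. Give $Y$ a left-invariant metric and a smooth $\Lambda$--invariant triangulation.

\begin{lemma}
There is $q\geq1$ such that, for $1\leq j<d$, every finitely supported $j$--cocycle $z$ on $Y$ is $\delta b$ for some $b$ with $\|b\|=O(\|z\|^q)$.
\end{lemma}

\begin{proof}
By Poincar\'e duality, $z$ is a cycle of dimension $d-j\geq1$ in the dual cell complex, and we must fill it. We may treat the components of its support separately, and translate each by $\Lambda$ to lie within distance $O(\|z\|)$ of the identity. In exponential coordinates, it then lies in a Euclidean ball of radius polynomial in $\|z\|$. On this ball, the Euclidean and left-invariant metrics agree up to a polynomial factor. So the Euclidean cone on the cycle has polynomial volume. The Federer--Fleming deformation theorem (see \cite{E}, Section 10.3) replaces the cone by a cellular filling whose norm is at most a constant times this volume.
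\end{proof}

\begin{theorem}
Let $\bS$ have genus $g\geq2$ and $p\geq0$ punctures. Let $\Lambda$ be a finitely generated virtually nilpotent group of Hirsch length $d$. If there is a regular map $\Lambda\to\T$, then $d\leq2g-3+p$.
\end{theorem}

\begin{proof}
Suppose that $d>n$. Passing to a subgroup of finite index, we may assume that $\Lambda$ is torsion-free and nilpotent. Let $Y$ be as above. Composing with an equivariant map from the vertices of $Y$ to $\Lambda$ gives a Lipschitz map from these vertices to $\T$, with fibers of bounded cardinality. Let $Y_\rho$ be the subcomplex spanned by the vertices within $\rho$ edges of a base vertex. The number of its cells grows polynomially in $\rho$. Fix $\epsilon>0$ with $q^n\epsilon<1$. For large $R$, Lemma 4.1 gives $u^*$ and $\kappa$ on $Y_R$, with all $\|u^*c\|$ and $\|\kappa c\|$ of order $O(R^\epsilon)$. Extend these cochains by zero to $Y$.

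We extend $\kappa$ to the degrees $j=n,\dots,1$ as before, but halve the radius at each step. Suppose that $u^*=\delta\kappa+\kappa\delta$ holds on $Y_\rho$ in degrees $>j$, where $\rho=R/2^{n-j}$. For a $j$--cell $c$, the cochain $z_c=u^*c-\kappa\delta c$ is then a cocycle on $Y_\rho$. Divide its support into components, calling two $j$--simplices adjacent if they are faces of a common $(j+1)$--simplex. Each component has diameter $O(\|z_c\|)$, which is $o(R)$. Let $z'$ be the part of $z_c$ on the components that meet $Y_{\rho/2}$. Every $(j+1)$--simplex with a face in the support of $z'$ lies in $Y_\rho$, and $z'$ agrees with $z_c$ on all its faces. So $z'$ is a cocycle on all of $Y$. As $j\leq n<d$, Lemma 4.3 gives a primitive of $z'$, which we take as $\kappa c$. The identity now holds on $Y_{\rho/2}$ in degrees $\geq j$. Each step raises the bound on the norms to the power $q$, so they stay $O(R^{q^n\epsilon})=o(R)$, as required. Again $\kappa$ is zero on all but finitely many cells.

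For each $0$--cell $c$, the integer function $z_c$ is constant on the connected complex $Y_{R/2^n}$, which has at least $R/2^n$ vertices. Since $\|z_c\|=o(R)$ uniformly in $c$, all these constants are zero. This contradicts (\ref{sum}).
\end{proof}

\begin{corollary}
Let $\bS$ have genus $g\geq2$ and $p\geq0$ punctures. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $d\leq2g-3+p$;
\item[\rm(ii)] $\Z^d$ is isomorphic to a subgroup of $\T$;
\item[\rm(iii)] $\Z^d$ embeds coarsely in $\T$;
\item[\rm(iv)] there is a regular map $\Z^d\to\T$.
\end{itemize}
For $g\geq3$, they are also equivalent to the existence of a $d$--dimensional quasi-flat in $\T$.
\end{corollary}

\begin{proof}
The subgroup $\Z^n$ described after Theorem 4.1 shows that (i) implies (ii). Clearly (ii) implies (iii), and (iii) implies (iv). By Theorem 4.2, (iv) implies (i). By (P1) and (P2), this subgroup $\Z^n$ is undistorted in $\M(\bS)$. So for $g\geq3$ it is undistorted in $\T$, and (i) gives a quasi-flat. Conversely, a quasi-flat is a regular map.
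\end{proof}

\noindent\textbf{Remark}\quad Suppose that the surface also has $b$ boundary components, fixed pointwise, and define the Torelli group by the action on the homology of the capped-off closed surface. Then Theorems 4.1 and 4.2 and Corollary 4.1 hold with $2g-3+p+2b$ in place of $2g-3+p$. Indeed, gluing a twice-punctured disk to each boundary component embeds this group in the Torelli group of a surface with $p+2b$ punctures. The image contains the subgroup $\Z^{2g-3+p+2b}$ described above, if the separating curves are chosen to include the boundaries of these disks.

\medskip
Because horospheres are coarsely embedded, Theorem 4.2 also restricts subgroups that contain no copy of $\Z^2$.

\begin{corollary}
Let $\bS$ be closed of genus $g\geq2$, and let $M$ be a closed, negatively curved, locally symmetric manifold. If $\pi_1(M)$ is a subgroup of $\T$, or merely embeds coarsely in $\T$, then $\dim M\leq2g-2$.
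\end{corollary}

\begin{proof}
A horosphere in the universal cover of $M$ is a nilpotent Lie group of dimension $\dim M-1$, and this group contains a lattice. The lattice acts properly by isometries on the universal cover, so it embeds coarsely in $\pi_1(M)$, and hence in $\T$. By Theorem 4.2, $\dim M-1\leq2g-3$.
\end{proof}

\end{document}
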